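\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\lc}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Endpoint bounds for square functions and radial multipliers]
{Endpoint bounds for square functions and radial Fourier multipliers
beyond the Stein--Tomas range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

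After a survey of Stein's square function, radial multipliers and local
smoothing, we show that the endpoint square function bound of Lee, Rogers and
Seeger holds in any open range of exponents in which the non-endpoint bounds
hold. We then remove the $\eps$-loss from the local smoothing inequality and
characterize radial $L^p$ multipliers by their kernels. In the plane the results
are unconditional and the ranges are optimal.

\section*{Overview}

\subsubsection*{Square functions}
Throughout, $d\ge2$ and
\[
n=d-1,\qquad q_d=\tfrac{2d}{d-1},\qquad \alpha(q)=d(\tfrac12-\tfrac1q).
\]
Let $R^\alpha_t$ be the operator with multiplier $(1-|\xi|^2/t^2)_+^\alpha$.
Stein's square function
$G_\alpha f=(\int_0^\infty|\partial_tR_t^\alpha f|^2\,t\,dt)^{1/2}$
was conjectured to satisfy
\begin{equation}\label{nonend}
\|G_\alpha f\|_q\lc\|f\|_q\quad\text{for all }\alpha>\alpha(q)
\end{equation}
when $q_d\le q<\infty$. Carbery \cite{Ca1} proved this for $d=2$. Lee, Rogers and
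Seeger \cite{LRS1} obtained the range $q>2+4/d$, which was enlarged for $d\ge3$ by
Lee \cite{Lee} and by Gan, Oh and Wu \cite{GOW}, among others.

At the critical index, Lee, Rogers and Seeger \cite{LRS} proved that
$G_{\alpha(q)}$ maps $L^{q,2}$ to $L^q$ for $q>\frac{2(d+1)}{d-1}$. Their proof uses
the Stein--Tomas theorem, and they asked for results outside its range. Kim
\cite{Kim} obtained the full range $q>q_d$ for radial functions. For a single
Bochner--Riesz mean, Tao \cite{Ta1} had shown that non-endpoint bounds imply
endpoint bounds. We know of no earlier result of this kind for $G_\alpha$.

\subsubsection*{Radial multipliers}
Let $T_m$ be the operator with multiplier $m(|\xi|)$ and let
$M_mf=\sup_{t>0}|T_{m(t\cdot)}f|$. These are linked to the square function by
Carbery's inequality \cite{Ca2}
\begin{equation}\label{carbery}
M_mf(x)\lc\|m\circ\exp\|_{L^2_\alpha(\R)}\,G_\alpha f(x),\qquad\alpha>1/2.
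\end{equation}
Fix $\varphi\in C_c^\infty(1/2,2)$ with $\sum_k\varphi(2^{-k}s)=1$ for $s>0$.
Garrig\'os and Seeger \cite{GS} asked whether there is a $p>1$ for which
\begin{equation}\label{char}
\|T_m\|_{L^p\to L^{p,\nu}}\approx
\sup_{t>0}\big\|\cF^{-1}[\varphi(|\cdot|)m(t|\cdot|)]\big\|_{L^{p,\nu}}
\end{equation}
with $\nu=p$. They proved the analogue for radial functions when
$1<p<\frac{2d}{d+1}$. No larger range is possible, since for $p\ge\frac{2d}{d+1}$
the right-hand side does not control $\|m\|_\infty$. Heo, Nazarov and Seeger
\cite{HNS} proved \eqref{char} for $d\ge4$ and $1<p<\frac{2d-2}{d+1}$. For
multipliers compactly supported away from the origin, Cladek \cite{Cl} obtained the
range $p<36/29$ when $d=4$, and a restricted strong type bound for $p<13/12$ when
$d=3$. To our knowledge \eqref{char} has been open for every $p\in(1,2)$ in
dimensions two and three. This is the other problem posed in \cite{LRS}.

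\subsubsection*{Local smoothing}
We write $\mathrm{LS}(q)$ for the assertion that
\[
\|e^{it|D|}g\|_{L^q(\R^d\times[-R,R])}\lc_\eps R^{n(\frac12-\frac1q)+\eps}\|g\|_q,
\qquad R\ge1,\ \eps>0,
\]
when $\widehat g$ is supported in a fixed compact subset of $\R^d\setminus\{0\}$.
For $L\ge1$ let $\Theta_L$ be a maximal $L^{-1/2}$-separated subset of $S^n$.
Consider functions $g_\om$ on $\R^{d+1}$, $\om\in\Theta_L$, with spectrum in
\begin{equation}\label{sector}
\{(\xi,\xi_{d+1}):|\xi|\approx1,\ |\xi/|\xi|-\om|\lc L^{-1/2},\
|\xi_{d+1}-|\xi||\lc L^{-1}\}.
\end{equation}
Bourgain and Demeter \cite{BD} proved
\begin{equation}\label{dec}
\Big\|\sum_\om g_\om\Big\|_q\lc_\eps L^\eps\Big(\sum_\om\|g_\om\|_q^2\Big)^{1/2},
\qquad q=\tfrac{2(d+1)}{d-1},
\end{equation}
which gives $\mathrm{LS}(q)$ for this $q$. We write SF for the inequality
\[
\Big\|\sum_\om g_\om\Big\|_{q_d}\lc_\eps
L^\eps\Big\|\Big(\sum_\om|g_\om|^2\Big)^{1/2}\Big\|_{q_d}.
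\]
For $d=2$, Guth, Wang and Zhang \cite{GWZ} proved both SF and $\mathrm{LS}(4)$.
For $d\ge3$, Gan, He, Li and Wu \cite{GHLW} proved $\mathrm{LS}(q)$ below the
decoupling exponent. OpenAI has recently announced $\mathrm{LS}(q_d)$ in all
dimensions (see \cite{OAI} for $d=3$ and \cite[Theorem 1.2]{Wa} in general), and
Temur \cite{Te1}, \cite{Te2} has derived SF from that work. These last results are
preprints which we have not verified, so we keep them as explicit hypotheses.

All of these estimates lose at least a logarithm. A bound with $\eps=0$ was known
for $d\ge4$ and $q>2+\frac4{d-3}$ \cite{HNS}. Whether there is one for $d=2,3$ is
recorded as an open problem in \cite{GHLW}.

\section{Endpoint results}

\begin{theorem}\label{sq}
Let $q_d\le q_0<\infty$. Assume either \eqref{nonend} for $q=q_0$, or
$\mathrm{LS}(q_0)$. Then
\begin{equation}\label{end}
\|G_{\alpha(q)}f\|_q\lc\|f\|_{L^{q,2}},\qquad q_0<q<\infty.
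\end{equation}
\end{theorem}

By \cite{LRS1}, the endpoint bound therefore holds unconditionally for $q>2+4/d$.
This is larger than the Stein--Tomas range in every dimension, and for $d=2$ it is
the full range $q>4$. The bound also holds in the interior of the ranges of
\cite{Lee}, \cite{GOW}, \cite{GHLW}, and given $\mathrm{LS}(q_d)$ it holds for all
$q>q_d$. The condition $q>q_d$ and the Lorentz index $2$ cannot be relaxed
\cite{LRS}. The other theorems of \cite{LRS} extend in the same way.

\begin{theorem}\label{max}
Let $q_0$ be as in Theorem \ref{sq}, $q_0<q<\infty$ and $q'\le\nu\le\infty$.

(i) If $m$ is supported in $(1/2,2)$, then
$\|M_mf\|_q\lc\|m\|_{B^2_{\alpha(q),\nu}}\|f\|_{L^{q,\nu'}}$. In particular
$\|\sup_{t>0}|R_t^{\alpha(q)-1/2}f|\|_q\lc\|f\|_{L^{q,1}}$.

(ii) If $\sup_{t>0}\|\varphi\,m(t\cdot)\|_{B^2_{\alpha(q),\nu}}<\infty$, then $T_m$
maps $L^{q'}$ to $L^{q',\nu}$.
\end{theorem}

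For the remaining results put
\[
q_*=\begin{cases}\frac{2d}{d-1}&\text{if SF and }\mathrm{LS}(q_d)
\text{ hold in dimension }d,\\[2pt]
\frac{2(d+1)}{d-1}&\text{otherwise.}\end{cases}
\]

\begin{theorem}\label{mult}
The equivalence \eqref{char} holds for $1<p<q_*'$ and $p\le\nu\le\infty$.
\end{theorem}

Thus \eqref{char} holds unconditionally in the optimal range $1<p<4/3$ when $d=2$,
and for $1<p<\frac{2(d+1)}{d+3}$ when $d\ge3$. Given the announced results above, it
holds in the optimal range in all dimensions. The theorem follows from an estimate
for the wave equation. Fix a radial $\beta\in C_c^\infty(\{1/4<|\xi|<4\})$ with
$0\le\beta\le1$ and $\beta=1$ for $1/2\le|\xi|\le2$, and let
$Uf(y,t)=\beta(D)e^{it|D|}f(y)$.

\begin{theorem}\label{wave}
For $q_*<q<\infty$,
\[
\int_1^\infty\!\!\int_{\R^d}|t^{-n/2}Uf(y,t)|^q\,dy\;t^n\,dt\lc\|f\|_q^q.
\]
\end{theorem}

\begin{corollary}\label{ls}
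For $q_*<q<\infty$ and $s=\frac{d-1}2-\frac dq$,
\[
\|e^{it|D|}f\|_{L^q(\R^d\times[1,2])}\lc\|f\|_{B^q_{s,q}}\lc\|f\|_{L^q_s}.
\]
\end{corollary}

As in \cite{HNS} and \cite{LRS}, we prove restricted weak type bounds at a height
$\la$, after discarding spheres which are too densely packed. The estimates with an
$\eps$-loss are affordable at scales which are powers of $\la$, so the task is to
control interactions at larger distances. For Theorem \ref{sq} this is done in
\S\ref{sparse}, with a variant of Tao's sparse decomposition \cite{Ta2}. For Theorem
\ref{wave} we attach to a set of spheres the energy of the wave packets passing
through it (\S\ref{packets}). We show in \S\ref{energy} that this energy is almost
superadditive, with constant one, from each scale to the next. The error comes from
tangent spheres, and it is summable because of a tangency bound with a power gain,
proved in Appendix \ref{app}.

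\section{Convolution with spherical measures}\label{sph}

Let $\sigma_r$ be surface measure on $\{|x|=r\}$ and $I_j=[2^j,2^{j+1}]$. Call
$\psi$ \emph{admissible} if it is radial, smooth and supported in the unit ball, and
$\widehat\psi$ vanishes to order $10d$ at the origin. Put
\[
S^\psi_jF=\int_{I_j}\psi*\sigma_r*F(r,\cdot)\,dr,\qquad
[F]_{j,b}=\Big(\int_{I_j}|F(r,\cdot)|^b\frac{dr}r\Big)^{1/b}.
\]

\begin{proposition}\label{main}
For admissible $\psi$, the inequality
\begin{equation}\label{Sph}
\Big\|\sum_{j\ge0}S_j^\psi F\Big\|_p\lc
\Big(\sum_{j\ge0}2^{jd}\|[F]_{j,b}\|_p^p\Big)^{1/p}
\end{equation}
holds

(i) for $b=2$ and $1<p<q_0'$, if $q_0$ is as in Theorem \ref{sq};

(ii) for $b=p$ and $1<p<q_*'$.
\end{proposition}

Part (i) is proved in \S\ref{sparse}. In this section we deduce everything else from
part (i) and Theorem \ref{wave}. Let $\phi=\cF^{-1}\beta$. The asymptotics of Bessel
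functions give
\begin{equation}\label{bessel}
\widehat\sigma_r(\xi)\beta(\xi)=r^{n/2}\sum_\pm a_\pm(r,\xi)e^{\pm ir|\xi|}\beta(\xi),
\qquad r\ge1,
\end{equation}
where the $a_\pm(r,\cdot)$ lie in a bounded subset of $C_c^\infty$.

\begin{lemma}\label{scaling}
(a) If \eqref{Sph} holds with $\phi$ in place of $\psi$, then it holds for every
admissible $\psi$.

(b) Let $q_0$ be as in Theorem \ref{sq} and $p_0=q_0'$. For admissible $\psi$,
\begin{equation}\label{lossy}
\|S_j^\psi F\|_{p_0}\lc_\delta2^{j(d/p_0+\delta)}\|[F]_{j,2}\|_{p_0},
\qquad j\ge0,\ \delta>0.
\end{equation}
\end{lemma}

\begin{proof}
Trivially $\|S_j^\phi F\|_p\lc2^{jd}\|[F]_{j,b}\|_p$, so \eqref{Sph} for $\phi$
extends to sums over all $j\in\Z$. By scaling it then holds for
$\phi_k=2^{kd}\phi(2^k\cdot)$ with constant $O(2^{-kd/p'})$. We can write
$\psi=\sum_{k\in\Z}\psi_k*\phi_k$ with $\|\psi_k\|_1\lc2^{-10d|k|}$, and (a) follows.

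The same argument reduces (b) to the case of $\phi$, which is dual to
\[
\Big\|\Big(\int_{I_j}|r\,\sigma_r*\phi*f|^2\frac{dr}r\Big)^{1/2}\Big\|_{q_0}
\lc2^{j(d-d/q_0+\delta)}\|f\|_{q_0}.
\]
This follows from $\mathrm{LS}(q_0)$ by \eqref{bessel} and H\"older's inequality. To
derive it from \eqref{nonend}, let $K$ be radial and supported where $|x|\in I_j$,
with $\|K\|_2\le2^{jd/2}$. If $m(|\xi|)=\beta(\xi)\widehat K(\xi)$, then
$\|m\circ\exp\|_{L^2_\alpha}\lc2^{j(\alpha+d/2)}$. So
$|K*\phi*f|\lc2^{j(\alpha+d/2)}G_\alpha f$ by \eqref{carbery}. Take the supremum over
$K$, with $\alpha=\alpha(q_0)+\delta$.
\end{proof}

\subsubsection*{Proof of Proposition \ref{main}(ii)}
For $b=p=q'$, the dual of \eqref{Sph} for $\phi$ is
$\int_1^\infty\|r^{-n}\sigma_r*\phi*f\|_q^q\,r^ndr\lc\|f\|_q^q$. This follows from
\eqref{bessel}, Theorem \ref{wave} and complex conjugation. \qed

\subsubsection*{Proofs of Theorems \ref{sq} and \ref{max}}
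It is shown in \cite[Remark 4.3]{LRS} that the conclusions hold for $q>p'$ if, for
some $1<p<\frac{2d}{d+1}$, one has the inequality of \cite[Proposition 2.1]{LRS}:
\[
\Big\|\sum_{j\ge1}\int\!\!\int_{I_j}\psi*\sigma_{rt}*\eta*F_{t,j}(r,\cdot)\,dr\,d\mu(t)
\Big\|_p^p\lc\sum_{j\ge1}2^{jd}\Big\|\int[F_{t,j}]_{j,2}\,d\mu(t)\Big\|_p^p.
\]
Here $\eta$ is a Schwartz function and $\mu$ is a probability measure on $[1,2]$. For
$1<p<q_0'$ this follows from Minkowski's inequality and Proposition \ref{main}(i),
applied to $F(r,\cdot)=\sum_j\int1_{I_j}(r/t)F_{t,j}(r/t,\cdot)\,t^{-1}d\mu(t)$. \qed

\subsubsection*{Proof of Theorem \ref{mult}}
The lower bound for the operator norm follows by testing on dilates of
$\cF^{-1}[\varphi(|\cdot|)]$. For the upper bound we argue as in \cite{HNS},
\cite{HNS2}. We use \cite[Theorem 4.2]{LRS}, whose scalar case is as follows. Let
$1<p<2$, $p\le\nu\le\infty$ and $\eps>0$. Suppose that, for each $\ell\ge0$, each of
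the kernels $\mathcal K_k$, $k\in\Z$, is a sum $\mathcal K'+\mathcal K''$, where
$\mathcal K'$ is supported in $\{|x|\le2^{\ell+10}\}$,
$\|\cF\mathcal K'\|_\infty\le A$, and
\begin{equation}\label{long}
\Big\|\sum_{y\in\Z^d}c_y\,\mathcal K''*a_y\Big\|_{L^{p,\nu}}
\le A\,2^{\ell(\frac dp-\frac d2-\eps)}\|c\|_{\ell^p}
\end{equation}
for all $a_y$ supported in $2^\ell(y+[0,1)^d)$ with $\|a_y\|_2\le1$. If
$\widehat\eta$ is smooth and supported in $\{1/4\le|\xi|\le4\}$, then the operator
with multiplier $\sum_k(\widehat\eta\,\cF\mathcal K_k)(2^{-k}\xi)$ maps $L^p$ to
$L^{p,\nu}$ with norm $O(A)$.

Choose an admissible $\psi$ with $\widehat\psi\ne0$ for $1/4\le|\xi|\le4$. We take
$\widehat\eta=\beta/\widehat\psi$ and $\mathcal K_k=\psi*K$, where
$K=K_\circ(|\cdot|)=\cF^{-1}[\varphi(|\cdot|)m(2^k|\cdot|)]$, and we let
$\mathcal K'=\psi*(K1_{|x|\le2^{\ell+2}})$. Since
$|\widehat\psi\,\widehat\sigma_r|\lc r^n(1+r)^{-n/2}$ and $p'>q_d$,
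\[
\|\cF\mathcal K'\|_\infty\lc\int|K(x)|(1+|x|)^{-n/2}dx\lc\|K\|_{L^{p,\nu}}.
\]
Give $\Z^d\times(2^{\ell+2},\infty)$ the product of counting measure and $r^ndr$, and
consider
\[
h\mapsto\sum_y\int h(y,r)\,\psi*\sigma_r*a_y\,dr.
\]
For $p<p_1<q_*'$ this operator has norm $O(2^{\ell(d/p_1-d/2)})$ on $L^{p_1}$, by
Proposition \ref{main}(ii). On $L^1$ it has norm $O(2^{\ell/2})$, because
$\psi*\sigma_r*a_y$ has $L^2$ norm $O(r^{n/2})$ and support of measure
$O(2^\ell r^n)$. By real interpolation its norm on $L^{p,\nu}$ is
$O(2^{\ell(d/p-d/2-\eps)})$ for some $\eps>0$. Now take $h(y,r)=c_yK_\circ(r)$.
Minkowski's inequality in $L^{\nu/p}$, applied to distribution functions, gives
$\|h\|_{L^{p,\nu}}\lc\|c\|_{\ell^p}\|K\|_{L^{p,\nu}}$. This proves \eqref{long}. \qed

\subsubsection*{Proof of Corollary \ref{ls}}
We use the sharp function, as in \cite{LRS1}. Let $\chi\in C_c^\infty(1/2,4)$ and
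$u_k=2^{-ks}\chi(t)e^{it|D|}\beta(2^{-k}D)f_k$ for $k\ge1$. Low frequencies are
harmless, so it suffices to show $\|\sum u_k\|_q^q\lc\sum\|f_k\|_q^q$. By Theorem
\ref{wave} and scaling, $\|u_k\|_q+2^{-k}\|\nabla u_k\|_q\lc\|f_k\|_q$.

Let $O_{k,l}(w)$ be the mean oscillation of $u_k$ on the dyadic cube of side $2^{l-k}$
containing $w\in\R^{d+1}$. We claim that $\|O_{k,l}\|_q\lc2^{-\eps|l|}\|f_k\|_q$ for
some $\eps>0$. For $l\le0$ this is Poincar\'e's inequality. For $l>0$ it holds with
$\eps=0$ for all $q_*<q<\infty$, so by interpolation we need only consider
$q=\infty$, $s=n/2$. The kernel is then $O(2^k(1+2^k||x|-t|)^{-N})$. If $l\le k$,
then up to an error $O(2^{-l})$ only the part of $f_k$ on a shell of measure
$O(2^{l-k})$ affects a given cube. Conservation of energy bounds the mean of $|u_k|$
on the cube by $C2^{-l/2}\|f_k\|_\infty$. For $l>k$ the same bound follows from the
case $l=k$ and the support of $\chi$. This proves the claim.

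The dyadic sharp function of $\sum u_k$ is at most $\sum_l(\sum_kO_{k,l}^q)^{1/q}$,
and the theorem of Fefferman and Stein \cite{FS} finishes the proof. \qed

\section{Proof of Proposition \ref{main}(i)}\label{sparse}

Let $p_0=q_0'$, choose an admissible $\psi$ with $\widehat\psi\neq0$ for
$1/4\le|\xi|\le4$, and put $\Psi=\psi*\psi$. By Lemma \ref{scaling}(a) it suffices to
prove \eqref{Sph} for $\psi*\Psi$. For $y\in\Z^d$ let $a_{j,y}$ be supported in
$I_j$, and set
\[
g_{j,y}=\int a_{j,y}(r)\,\Psi*\sigma_r(\cdot-y)\,dr.
\]
Taking $F=\sum_ya_{j,y}(r)\psi(\cdot-y)$ in \eqref{lossy} gives
\begin{equation}\label{lossy2}
\Big\|\sum_yg_{j,y}\Big\|_{p_0}\lc_\delta2^{j(\frac d{p_0}-\frac12+\delta)}
\Big(\sum_y\|a_{j,y}\|_2^{p_0}\Big)^{1/p_0}.
\end{equation}
Now assume $\|a_{j,y}\|_2^2\le2^j$. By averaging over translates of $\Z^d$, it is
enough to show $\|\sum c_{j,y}\psi*g_{j,y}\|_p^p\lc\sum2^{jd}|c_{j,y}|^p$, uniformly
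in the $a_{j,y}$. By real interpolation this follows from
\begin{equation}\label{rwt}
\Big|\Big\{\Big|\sum_j\sum_{y\in Y_j}\psi*g_{j,y}\Big|>\la\Big\}\Big|
\lc_\eps\la^{-p_0+C\eps}V,\qquad V=\sum_j2^{jd}\#Y_j,
\end{equation}
for finite sets $Y_j\subset\Z^d$ and small $\eps>0$. Since $\|g_{j,y}\|_1\lc2^{jd}$,
we may assume that $\la$ is large.

\subsubsection*{Reduction to separated clusters}
The points of $Y_j$ lying in dyadic $2^j$-cubes with more than $\la^2$ points of
$Y_j$ contribute on a set of total measure $O(\la^{-2}V)$. We discard them. Let
$M=M(d)$ be large, $J=\lceil2/\eps\rceil$ and $\ell_i=\la^{3M^i}$. The terms with
$2^j\le\ell_J$ satisfy \eqref{rwt}, by \eqref{lossy2} with $\delta$ small. We discard
them too.

For $y\in Y_j$ let $n_i(y)=\#(Y_j\cap B(y,\ell_i))$. As $1\le n_0\le n_J\lc\la^2$,
we can assign to $y$ a type $i<J$ with $n_{i+1}(y)\lc\la^\eps n_i(y)$. Fix $i$ and
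put $L=2\ell_i$. Choose a maximal $L$-separated set of centers $y_Q$ among the points
of $Y_j$ of type $i$, and partition these points into clusters $Q$ lying within
distance $L$ of $y_Q$. The balls $B(y_Q,\ell_i)$ are disjoint. So within distance
$\ell_{i+1}/2$ of $y_Q$ there are $O(\la^\eps)$ centers with
$n_i(y_{Q'})\ge n_i(y_Q)$. Coloring the centers greedily, in decreasing order of
$n_i$, we obtain $O(\la^\eps)$ classes, in each of which the centers are
$cL^M$-separated.

Restrict to one type, one color and one residue class of $j$ modulo $10$. For
$Q\subset Y_j$ let $g_Q=\sum_{y\in Q}g_{j,y}$. By Chebyshev's inequality, \eqref{rwt}
follows if we find functions $B_Q$ with
\begin{equation}\label{goal3}
\sum_Q\|g_Q-B_Q\|_1\lc\la^{1-p_0+\eps}V,\qquad
\Big\|\sum_Q\psi*B_Q\Big\|_2^2\lc\la^{2-p_0+\eps}V.
\end{equation}

\subsubsection*{A single cluster}
Translate so that $y_Q=0$, and let $\Psi_1(s)=\int_{\R^n}\Psi(s,x')\,dx'$. Replacing
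a sphere by its tangent plane shows that, for $|y|\le L$, $r\ge L^3$, $s>0$ and
$\theta\in S^n$,
\begin{equation}\label{far}
\Psi*\sigma_r(s\theta-y)=\Psi_1(s-y\cdot\theta-r)+O(L^2/r)1_{|s-r|\le2L}.
\end{equation}
Define $h_Q(s,\theta)=\sum_{y\in Q}(\Psi_1*a_{j,y})(s-y\cdot\theta)$ on
$\R\times S^n$. We claim that
\begin{equation}\label{cluster}
\|h_Q\|_{p_0}^{p_0}\lc\la^\eps2^j\#Q.
\end{equation}
Split $I_j$ into intervals $I$ of dyadic length $R\approx L^5$, and split the
$a_{j,y}$ accordingly. The resulting pieces $h_{Q,I}$ have boundedly overlapping
supports, and their norms do not change if $I$ is translated to $[R,2R]$. After this
translation, \eqref{far} and \eqref{lossy2} give
\[
\|h_{Q,I}\|_{p_0}\lc R^{\frac1{p_0}-\frac12+\delta}
\Big(\sum_{y\in Q}\|a_{j,y}\|_{L^2(I)}^{p_0}\Big)^{1/p_0}
+\frac{L^3}R\sum_{y\in Q}\|a_{j,y}\|_{L^{p_0}(I)}.
\]
The first term dominates, because $\#Q\le L$. H\"older's inequality in $I$ yields
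\eqref{cluster} if $\delta$ is small.

Let $b_Q=h_Q\min(1,\la/|h_Q|)$. Then
\[
\|h_Q-b_Q\|_1\le\la^{1-p_0}\|h_Q\|_{p_0}^{p_0},\qquad
\|b_Q\|_2^2\le\la^{2-p_0}\|h_Q\|_{p_0}^{p_0},
\]
and $\|\nabla_\theta b_Q\|_2\le\|\nabla_\theta h_Q\|_2\lc L2^{j/2}\#Q$. Let
$b_Q'(s,\cdot)$ be the orthogonal projection of $b_Q(s,\cdot)$ onto the spherical
harmonics of degree at most $L^2$. These functions are supported where
$s\approx2^j$, so
\[
\|b_Q-b_Q'\|_1\lc2^{j/2}L^{-2}\|\nabla_\theta b_Q\|_2\lc L^{-1}2^j\#Q.
\]
Put $B_Q(y_Q+s\theta)=b_Q'(s,\theta)$. Then \eqref{far} and \eqref{cluster} give the
first inequality in \eqref{goal3}, and also $\sum_Q\|B_Q\|_2^2\lc\la^{2-p_0+\eps}V$.

\subsubsection*{Orthogonality}
Suppose that $B(y+\cdot)$ and $B'(y'+\cdot)$ involve only spherical harmonics of
degree at most $L^2$. The same is true of their Fourier transforms. On these
harmonics the $C^d(S^n)$ norm is at most $L^C$ times the $L^2(S^n)$ norm, with
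$C=C(d)$. Stationary phase on each sphere $|\xi|=\rho$, the boundedness of
$|\xi|^{-n/2}|\widehat\psi(\xi)|^2$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{orth}
|\langle\psi*B,\psi*B'\rangle|\lc L^C|y-y'|^{-n/2}\|B\|_2\|B'\|_2.
\end{equation}
(Compare the radial case in \cite[Lemma 2.3]{LRS}.) Note also that
$\|b_Q'(s,\cdot)\|_{L^2(S^n)}\lc\la$ for every $s$.

Fix $Q\subset Y_j$. It interacts with $O(\la^2)$ other clusters in $Y_j$, and by
\eqref{orth} these cross terms sum to $O(L^{C-Mn/2}2^{jd})$. For $k\le j-10$ it
interacts with $O(\la^22^{(j-k)d})$ clusters $Q'\subset Y_k$. For each of them
$|y_Q-y_{Q'}|\approx2^j$, and in the inner product we may restrict $B_Q$ to an annulus
of width $O(2^k)$ centered at $y_Q$. These cross terms therefore sum to at most a
constant times
\[
L^C\,2^{(j-k)d}\,2^{-jn/2}\,(2^{k}2^{jn})^{1/2}\,2^{kd/2}=L^C2^{-kn/2}2^{jd}.
\]
Since $2^k\gtrsim L^M$, all cross terms together are $O(V)$ if $M$ is large. This
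proves \eqref{goal3}. \qed

\section{Proof of Theorem \ref{wave}}\label{packets}

We identify $z=(y,t)$ with the sphere of center $y$ and radius $t$. For a finite set
$\cZ$ of such points let $V(\cZ)=\sum_{z\in\cZ}t^n$.

\begin{proposition}\label{light}
Let $\Lambda$ be sufficiently large. Let $\cZ\subset\R^d\times[1,\infty)$ be finite
and $1$-separated, and suppose that every $z=(y,t)\in\cZ$ satisfies
\begin{equation}\label{KT}
\#(\cZ\cap B(z,\rho))\le\Lambda\rho\quad\text{for }1\le\rho\le t/2.
\end{equation}
If $f\in L^2$ and $\|f\|_\infty\le1$, then
\begin{equation}\label{lightineq}
\sum_{z\in\cZ}t^n|t^{-n/2}Uf(z)|^{q_*}\lc_\eps
\Lambda^\eps\big(\|f\|_2^2+\Lambda^{-1}V(\cZ)\big).
\end{equation}
\end{proposition}

\subsubsection*{Deduction of the theorem}
Define $F_z$ by $\langle f,F_z\rangle=t^{n/2}Uf(z)$. By stationary phase,
$|F_z(x)|\lc_N(1+||x-y|-t|)^{-N}$. We average over translates of $\Z^{d+1}$, dualize
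and use real interpolation. It then suffices to show, for finite $1$-separated $\cZ$
and $V=V(\cZ)$, that
\[
\Big|\Big\{\Big|\sum_{z\in\cZ}F_z\Big|>2\la\Big\}\Big|\lc_\eps\la^{-q_*'+\eps}V.
\]
Since $\|F_z\|_1\lc t^n$, we may assume that $\la$ is large.

Put $\Lambda=\la^{d+2}$ and call $z$ heavy if \eqref{KT} fails. By Vitali's lemma
there are disjoint balls $B(z_l,\rho_l)$ violating \eqref{KT} whose triples cover the
heavy points. The shells $\{||x-y|-t|\le\la\}$ of the heavy points are therefore
contained in a set of measure
\[
\lc\la^d\sum_l\rho_lt_l^n\lc\la^d\Lambda^{-1}V=\la^{-2}V.
\]
Outside this set the sum of the heavy $F_z$ has $L^1$ norm $O(\la^{-1}V)$. So that
sum exceeds $\la$ only on a set of measure $O(\la^{-2}V)$.

Let $g$ be the sum of the remaining $F_z$, $X=\{|g|>\la\}$ and $f=1_X\,g/|g|$. By
H\"older's inequality and \eqref{lightineq},
\[
\la|X|\le|\langle f,g\rangle|\lc
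V^{1/q_*'}\Lambda^\eps\big(|X|+\Lambda^{-1}V\big)^{1/q_*}.
\]
Hence $|X|\le\Lambda^{-1}V$ or $|X|\lc\la^{-q_*'+C\eps}V$, as required. \qed

\subsection*{Wave packets}
Choose functions $\chi_{L,\om}\ge0$, $\om\in\Theta_L$, homogeneous of degree zero and
supported where $|\xi/|\xi|-\om|\le2L^{-1/2}$, with $\sum_\om\chi_{L,\om}^2=1$ and
$|\partial^\alpha\chi_{L,\om}|\lc L^{|\alpha|/2}$ for $|\xi|\approx1$. Give
$\R^d\times\Theta_L$ the product of Lebesgue measure and counting measure, and set
\[
W_{L,\tau}f(x,\om)=\chi_{L,\om}(D)\beta(D)e^{i\tau|D|}f(x).
\]
Define $\widetilde W_{L,\tau}$ in the same way from a radial
$\tilde\beta\in C_c^\infty(\R^d\setminus\{0\})$ with $0\le\tilde\beta\le1$ and
$\tilde\beta\beta=\beta$. Both operators are contractions on $L^2$, and
\begin{equation}\label{repro}
\widetilde W_{L,\tau}^*W_{L,\tau}=\beta(D),\qquad
W_{L,\tau}=\widetilde W_{L,\tau}\widetilde W_{L',\tau'}^*W_{L',\tau'}.
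\end{equation}

For $w=(x,\tau)$ define the seminorm
\[
|w|_{L,\om}=|x\cdot\om+\tau|+L^{-1/2}|x-(x\cdot\om)\om|.
\]
Splitting $x$ into its components along and orthogonal to $\om$ gives two facts.
First,
\begin{equation}\label{compare}
|w|_{L',\om'}\lc1+|w|_{L,\om}\quad\text{if }L'\ge L,\ |\om'-\om|\lc L^{-1/2},\
|\tau|\lc L.
\end{equation}
Second, if $1\le\rho\le t/2$ and $L\le\rho t$, then
\begin{equation}\label{tosphere}
|(x,-t)|_{L,\om}\le\rho\ \Longrightarrow\
||x|-t|\lc\rho^3,\quad\Big|\frac x{|x|}-\om\Big|\lc\rho^{3/2}t^{-1/2}.
\end{equation}

Let $a$ be the product of $\chi_{L,\om}$, a fixed radial function in
$C_c^\infty(\R^d\setminus\{0\})$, and boundedly many factors $\chi_{L'',\om''}$ with
$L''\le L$. The usual integration by parts \cite{SSS} gives
\begin{equation}\label{kernel}
\Big|\int e^{i(x\cdot\xi+\tau|\xi|)}a(\xi)\,d\xi\Big|\lc_N
L^{-n/2}\Big(1+\frac{|w|_{L,\om}}{1+|\tau|/L}\Big)^{-N}.
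\end{equation}
If $S\ge L$ and $|\tau|\lc S$, we can insert $\sum_\theta\chi_{S,\theta}^2=1$. Then,
even if $a$ has factors with $L<L''\le S$, the integral is at most a constant times
\begin{equation}\label{kernel2}
\sum_\theta S^{-n/2}(1+|w|_{S,\theta})^{-N}.
\end{equation}
The sum is over the $O((S/L)^{n/2})$ directions $\theta\in\Theta_S$ with
$a\chi_{S,\theta}\not\equiv0$. Each term has integral $O(1)$ in $x$, so
\begin{equation}\label{sup}
\|W_{L,\tau}f\|_\infty+\|\widetilde W_{L,\tau}f\|_\infty
\lc(1+|\tau|/L)^{n/2}\|f\|_\infty.
\end{equation}

Let $\ka=\ka(d)>0$ be a small constant, to be fixed in \S\ref{energy}. For a set
$\cY$ of spheres define
\begin{gather*}
P_{L,\tau}(\cY)=\{(x,\om):|(x,\tau)-z|_{L,\om}\le L^\ka\text{ for some }z\in\cY\},\\
E_{L,\tau}(f,\cY)=\int_{P_{L,\tau}(\cY)}|W_{L,\tau}f|^2.
\end{gather*}

\subsection*{A single cube}
The following bound resembles the mixed norm estimates of \cite{GHLW}. What matters
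is that the loss is $L^\eps$, however large $\tau$ is.

\begin{lemma}\label{near}
Let $q=q_*$ and $\tau\ge L^3$. Let $\cY$ be a $1$-separated subset of a cube of side
$L$ in $\R^d\times[\tau+L,\tau+2L]$. If $f\in L^2$ and $\|f\|_\infty\le1$, then
\[
\sum_{z\in\cY}|Uf(z)|^q\lc_\eps L^\eps\tau^{n(q/2-1)}
\big(E_{L,\tau}(f,\cY)+L^{-1}\tau^n\big).
\]
\end{lemma}

\begin{proof}
We may assume that $L$ is large and that the cube lies over the origin of $\R^d$. Let
$F=1_{P_{L,\tau}(\cY)}W_{L,\tau}f$ and $E=\|F\|_2^2$. Then $F$ is supported where
$|x|\lc L$, and by \eqref{sup} we have $|F|\lc(\tau/L)^{n/2}$ and $E\lc L^C\tau^n$.
Put
\[
u=\sum_\om u_\om,\qquad
u_\om(\cdot,t)=\chi_{L,\om}(D)\tilde\beta(D)e^{i(t-\tau)|D|}F(\cdot,\om).
\]
By \eqref{repro} and \eqref{kernel}, $Uf=u+O(L^{-N}\tau^{n/2})$ on $\cY$.

Let $\zeta(t)=\zeta_0((t-\tau)/L)$, where $\zeta_0$ is a Schwartz function with
compact spectrum and $|\zeta_0|\ge1$ on $[1,2]$. Then $\zeta u_\om$ has spectrum in
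\eqref{sector}. In particular $\sum_{z\in\cY}|u(z)|^q\lc\|\zeta u\|_q^q$, and it
remains to show that
\begin{equation}\label{neargoal}
\|\zeta u\|_q^q\lc L^{C\eps}\tau^{n(q/2-1)}E.
\end{equation}

If $q=\frac{2(d+1)}{d-1}$, then $n(q/2-1)=2$, and \eqref{dec} and H\"older's
inequality give
\[
\|\zeta u\|_q^q\lc L^{1+C\eps}\sum_\om\|\zeta u_\om\|_\infty^{q-2}\|\zeta u_\om\|_2^2
\lc L^{1+C\eps}(\tau/L)^2LE.
\]

Now let $q=q_d$, so that SF and $\mathrm{LS}(q)$ hold, and put $H=L^\eps$. For each
$\om$ tile $\R^d$ by plates of dimensions $1\times L^{1/2}\times\dots\times L^{1/2}$
with normal $\om$. This splits $F$ into $O(L^C)$ pieces $F_T$, each with a direction
$\om_T$ and a center $x_T$. Write $u=\sum u_T$ accordingly, and let
$e_T=\|F_T\|_2^2$. By \eqref{kernel}, up to an error $O(L^{-N}E^{1/2})$ in $L^q$, the
function $\zeta u_T$ is supported where
\[
|t-\tau|\le HL,\qquad|(x-x_T,t-\tau)|_{L,\om_T}\le H^2.
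\]
For a fixed direction these sets have overlap $O(H^C)$. We apply SF, and then the
$\ell^2$-valued extension of $\mathrm{LS}(q)$ with initial time $\tau-R$, where
$R=L^3$. Times with $|t-\tau|>R$ are summed dyadically, using the decay of $\zeta$.
The result is
\begin{equation}\label{afterSF}
\|\zeta u\|_q\lc H^CR^{n(\frac12-\frac1q)}
\Big\|\Big(\sum_T|u_T(\cdot,\tau-R)|^2\Big)^{1/2}\Big\|_q+L^{-N}E^{1/2}.
\end{equation}

Define
\[
\Sigma_T=\{(s,\theta)\in\R\times S^n:|\theta-\om_T|\le5L^{-1/2},\
|s-x_T\cdot\theta|\le H^4\},
\]
and for $r\ge L^3$ let $\Sigma_T^r=\{(r+s)\theta:(s,\theta)\in\Sigma_T\}$. We have
\begin{equation}\label{shadow}
|u_T(\cdot,\tau-r)|^2\lc r^{-n}L^{n/2}e_T,\qquad
\int_{\R^d\setminus\Sigma_T^r}|u_T(\cdot,\tau-r)|\lc L^{-N}r^{n/2}e_T^{1/2}.
\end{equation}
Indeed $\|F_T\|_1^2\lc L^{n/2}e_T$, and the majorant \eqref{kernel2}, with $S=r$ and
time $-r$, is $O(r^{-n/2})$. By \eqref{tosphere}, apart from a part with integral
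$O(L^{-N}r^{n/2})$, it lives on vectors $v$ with $|v|=r+O(H^3)$ and
$|v/|v|-\om_T|\le4L^{-1/2}+O(H^2r^{-1/2})$. If $x'$ is in the plate of $T$, $x=x'+v$
and $\theta=x/|x|$, then $|x|=|v|+x_T\cdot\theta+O(1)$. So $x\in\Sigma_T^r$.

We first use \eqref{shadow} with $r=\tau$. For a family $\mathbb T$ of pieces let
$g=\sum_{T\in\mathbb T}u_T(\cdot,0)$. Then $\|g\|_2^2\le\sum_{\mathbb T}e_T$ and
$\sum_{\mathbb T}e_T=\langle\beta(D)f,g\rangle\lc\|g\|_1$. The Cauchy--Schwarz
inequality on $\bigcup_{\mathbb T}\Sigma_T^\tau$ gives a Carleson condition of
Chang--Fefferman type \cite{CF}:
\begin{equation}\label{carleson}
\sum_{T\in\mathbb T}e_T\lc\tau^n\Big|\bigcup_{T\in\mathbb T}\Sigma_T\Big|.
\end{equation}

Let $h_T$ be the mean of $|h|$ on $\Sigma_T$, and $\cM h=\sup_Th_T1_{\Sigma_T}$. This
plate maximal operator has norm $O(\log L)$ on $L^2$, and hence on $L^d$. (See
\cite{DP} for sharp bounds, and \cite{Te1} for a related use together with local
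smoothing.) To see this we may fix $\om_T$, since the caps have bounded overlap. In
rescaled coordinates $(s,v)\in\R\times\R^n$ we have
$\cM h\lc\sup_{|\eta|\le L}k_\eta*|h|$. Here $k_\eta(s,v)=k(s-\eta\cdot v,v)$, and
$k\ge0$ is a fixed Schwartz function with compact spectrum. Split the multiplier
$\widehat k(\varsigma,\xi+\varsigma\eta)$ into $O(\log L)$ pieces, where
$|\varsigma|\approx2^{-j}$ with $2^j<L$, or $|\varsigma|\lc2^{-j}\approx1/L$. On such
a piece each $\eta$-derivative gains $2^{-j}$, and for fixed $(\varsigma,\xi)$ the
support in $\{|\eta|\lc L\}$ has measure $O(2^{jn})$. Sobolev embedding on
$\eta$-cubes of side $2^j$ and Plancherel's theorem bound each piece by $O(1)$.

Applying \eqref{carleson} to the families $\{T:h_T>a\}$ and integrating in $a$, we get
$\sum e_Th_T^d\lc\tau^n\|\cM h\|_d^d$. Since $(q/2)'=d$, H\"older's inequality gives
$\sum e_Th_T\lc HE^{2/q}\tau^{n/d}\|h\|_d$. By duality,
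\[
\Big\|\sum_Te_T|\Sigma_T|^{-1}1_{\Sigma_T}\Big\|_{q/2}^{q/2}\lc H^C\tau^{n(q/2-1)}E.
\]
Finally $|\Sigma_T|\approx H^4L^{-n/2}$. Inserting \eqref{shadow} with $r=R$ in
\eqref{afterSF} and using polar coordinates, we find that the powers of $R$ cancel,
and \eqref{neargoal} follows.
\end{proof}

\section{Proof of Proposition \ref{light}}\label{energy}

The geometric input is the following lemma, proved in Appendix \ref{app}. Given
$\gamma>0$, put
\[
\cN_L(z)=\Big\{(x,\om)\in\R^d\times\Theta_L:||x-y|-t|\le L^\gamma,\
\Big|\om-\frac{x-y}{|x-y|}\Big|\le L^{\gamma-1/2}\Big\}.
\]

\begin{lemma}\label{tang}
There is $\gamma=\gamma(d)\in(0,\frac1{100})$ with the following property. Let
$B\subset\R^d$ be a cube of side $L$. Let $\cY_0,\cY_1$ be finite sets of spheres of
radii at least $L^{1-\gamma}$, with $\#\cY_1\le L^{1+\gamma}$. Let $\Gamma$ be the
union of the sets $\cN_L(z_0)\cap\cN_L(z_1)$ over the pairs
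$z_i=(y_i,t_i)\in\cY_i$ with $1/t_1-1/t_0\ge L^{-1-\gamma}$. Then
\[
|\Gamma\cap(B\times\Theta_L)|\lc L^{n-1/200}(\#\cY_0+\#\cY_1).
\]
\end{lemma}

In this section the constants $C$ in exponents do not depend on $\ka$. We take $\ka$
small in terms of them and of $\gamma$, and then $\Lambda$ large in terms of $\ka$.

\subsection*{Reductions}
Let $L_0=\Lambda^{1/\ka}$ and $L_{i+1}=L_i\lceil L_i^\ka\rceil$. By
$\mathrm{LS}(q_*)$ and Sobolev embedding on unit balls, the points with $t<L_0^4$
contribute $O(\Lambda^\eps\|f\|_{q_*}^{q_*})$ to \eqref{lightineq}. This is
acceptable, so we assume that $t\ge L_0^4$ on $\cZ$.

Next we use a random grid, as in \cite{NTV}. Take $I$ with $L_I$ larger than all the
radii, and $v$ uniformly distributed in $[0,L_I)^{d+1}$. The lattices
$v+L_i\Z^{d+1}$, $i\le I$, define nested grids of cubes. A given point is within
$L_i^{1-\ka}$ of the boundary of its $L_i$-cube, for some $i$, with probability at
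most $2(d+1)\sum_iL_i^{-\ka}\le1/2$. So for some $v$ we may discard such points and
keep half of the left side of \eqref{lightineq}. Points in different $L_i$-cubes are
then $L_i^{1-\ka}$-separated.

Let $\cZ_k=\{z\in\cZ:L_{k-1}\le t<L_k\}$. From now on $j$ and $k$ denote indices of
nonempty blocks. After splitting these into boundedly many residue classes, we may
assume that $L_{k-1}\ge L_j^2$ whenever $j<k$. By \eqref{KT},
\begin{equation}\label{count}
\#(\cZ_k\cap B)\le L_i^{1+C\ka}\quad\text{for balls $B$ of radius }O(L_i),\ i\le k.
\end{equation}

For an $L_i$-cube $Q$ let $\tau_Q$ be such that the time interval of $Q$ is
$[\tau_Q+L_i,\tau_Q+2L_i)$. Put
\[
\cE_k(g)=\sum_{L_0\text{-cubes }Q}E_{L_0,\tau_Q}(g,\cZ_k\cap Q).
\]
By Lemma \ref{near}, the proposition follows from
\begin{equation}\label{bessel2}
\sum_k\cE_k(f)\lc\|f\|_2^2+L_0^{-1/300}V(\cZ).
\end{equation}

\subsection*{One block}
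Let $A=n/2+4d/\gamma$. We say that $g\in L^2$ is \emph{tame} at $z=(y,t)$ if
\begin{equation}\label{tame}
|W_{L,\tau}g(x,\om)|\lc(t/L)^{n/2}\big(1+L/t+|(x,\tau)-z|_{L,\om}\big)^A
\end{equation}
for all $L\ge1$, $|\tau-t|\le2L$ and $(x,\om)$, with a uniform constant.

\begin{lemma}\label{block}
If $g$ is tame at every point of $\cZ_k$, then
\[
\cE_k(g)\le E_{L_k,0}(g,\cZ_k)+O(L_0^{-1/300}V(\cZ_k)).
\]
\end{lemma}

\begin{proof}
We consider two kinds of steps. In the first, $(L,L')=(L_i,L_{i+1})$ with $i\le k-3$,
$\cY=\cZ_k\cap Q'$ for an $L'$-cube $Q'$, and $\tau'=\tau_{Q'}$. In the second,
$(L,L')=(L_{k-2},L_k)$, $\cY=\cZ_k$ and $\tau'=0$. The lemma follows by summation if
we show in both cases that
\begin{equation}\label{step}
\sum_{L\text{-cubes }Q}E_{L,\tau_Q}(g,\cY\cap Q)
\le E_{L',\tau'}(g,\cY)+O(L^{-1/300}V(\cY)).
\end{equation}
Let $R$ be the largest radius in $\cY$. In both cases
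$L^{1+\ka}\le L'\le L^{1+3\ka}$, and on $\cY$ we have $L\le t-\tau'\le2L'$ and
$R+L'\le L^{C\ka}t$. Write $G=W_{L',\tau'}g$ and $P_Q=P_{L',\tau'}(\cY\cap Q)$. By
\eqref{tame},
\begin{equation}\label{height}
|G|^2\lc L^{C\ka}(R/L')^n\quad\text{on }P_Q.
\end{equation}

By \eqref{repro},
\[
W_{L,\tau_Q}g=\widetilde W_{L,\tau_Q}\widetilde W_{L',\tau'}^*(1_{P_Q}G)
+\widetilde W_{L,\tau_Q}\widetilde W_{L',\tau'}^*(1_{P_Q^c}G).
\]
The first term has $L^2$ norm at most $\|1_{P_Q}G\|_2$. We estimate the second at
$(x,\om)\in P_{L,\tau_Q}(\{z\})$, where $z\in\cY\cap Q$. Only points
$(x',\om')\notin P_Q$ with $|\om'-\om|\le4L^{-1/2}$ contribute. For these,
\eqref{compare} gives $|(x,\tau_Q)-z|_{L',\om'}\le CL^\ka\le(L')^\ka/2$, and
therefore
\[
|(x,\tau_Q)-(x',\tau')|_{L',\om'}\ge\tfrac12|(x',\tau')-z|_{L',\om'}
\ge\tfrac12(L')^\ka.
\]
By \eqref{kernel} and \eqref{tame} the second term is $O(L^{-N}R^{n/2})$. All the sets
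involved have measure $O(L^C)$, so with \eqref{height} we obtain
\begin{equation}\label{frames}
E_{L,\tau_Q}(g,\cY\cap Q)\le\int_{P_Q}|G|^2+O(L^{-1}R^n).
\end{equation}

It remains to bound the overlap of the $P_Q$, whose union is $P_{L',\tau'}(\cY)$. By
\eqref{tosphere},
\begin{equation}\label{incl}
P_{L',\tau'}(\{z\})\subset\cN_{L'}((y,t-\tau')),\qquad z\in\cY.
\end{equation}
In particular a point lies in at most $L^{C\ka}$ of the $P_Q$. Suppose that
$(x,\om)$ lies in two of them. The corresponding $z_0,z_1\in\cY$ satisfy
$|z_0-z_1|_{L',\om}\le2(L')^\ka$ and $|z_0-z_1|\ge L^{1-\ka}$. This forces
$|t_0-t_1|\gtrsim L^{1-\ka}$, so the curvatures $1/(t_i-\tau')$ differ by at least
$(L')^{-1-\gamma}$.

We apply Lemma \ref{tang} in each cube $B$ of a tiling of $\R^d$ by cubes of side
$L'$. Both families consist of the spheres $(y,t-\tau')$, $z\in\cY$, with $y$ within
$O(L')$ of $B$; this is permitted by \eqref{count}. It follows that the set of points
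lying in two of the $P_Q$ has measure $O((L')^{n-1/200}\#\cY)$. By \eqref{height},
\[
\sum_Q\int_{P_Q}|G|^2\le E_{L',\tau'}(g,\cY)+O(L^{C\ka-1/200}R^n\#\cY).
\]
Together with \eqref{frames} this proves \eqref{step}.
\end{proof}

\subsection*{Proof of \eqref{bessel2}}
Different blocks might use the same energy, so we remove the energy of each block
from $f$ before treating the next. Let
\[
\Omega_k=P_{L_k,0}(\cZ_k)\setminus\bigcup_{j>k}\bigcup_{z\in\cZ_j}\cN_{L_k}(z),
\qquad\Pi_k=W_{L_k,0}^*1_{\Omega_k}W_{L_k,0},
\]
and define recursively $f_k=f-\sum_{j<k}\Pi_jf_j$. Since $0\le\Pi_k\le I$, we have
$\|f_k-\Pi_kf_k\|_2^2\le\|f_k\|_2^2-\langle\Pi_kf_k,f_k\rangle$. Hence
\begin{equation}\label{tele}
\sum_k\int_{\Omega_k}|W_{L_k,0}f_k|^2\le\|f\|_2^2.
\end{equation}
By \eqref{kernel}, $\Pi_k$ has norm $O(L_k^{n/2})$ on $L^\infty$. As $L_k\ge L_j^2$
for $j<k$, induction gives $\|f_k\|_\infty\le L_k^{d/2}$ and
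$\|\Pi_kf_k\|_\infty\le L_k^d$.

We show that $f_k$ is tame at each $z\in\cZ_k$. Let $L,\tau,x,\om$ be as in
\eqref{tame}, and put $\rho=1+L/t+|(x,\tau)-z|_{L,\om}$ and $S=\max(L,t)\le\rho t$.
We claim that for $j<k$,
\begin{equation}\label{cross}
|W_{L,\tau}\Pi_jf_j(x,\om)|\lc(S/L)^{n/2}\times
\begin{cases}L_j^d&\text{always},\\ L_j^{-1}&\text{if }\rho\le L_j^{\gamma/4}.\end{cases}
\end{equation}
The first bound is \eqref{sup}. For the second, we use \eqref{kernel2}. The kernel of
$W_{L,\tau}W_{L_j,0}^*$ from $(x',\om')$ to $(x,\om)$ is at most a constant times
\[
\sum_\theta S^{-n/2}(1+|(x-x',\tau)|_{S,\theta})^{-N},
\]
where $|\theta-\om|\le4L^{-1/2}$ and $|\theta-\om'|\le4L_j^{-1/2}$. Suppose that
$|(x-x',\tau)|_{S,\theta}\le L_j^{\gamma/4}$ for one of these $\theta$. Then
$|(x',0)-z|_{S,\theta}\lc L_j^{\gamma/4}$ by \eqref{compare}. By \eqref{tosphere} we
get $(x',\om')\in\cN_{L_j}(z)$, so $(x',\om')\notin\Omega_j$. Thus each of the
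$O((S/L)^{n/2})$ pairs $(\theta,\om')$ contributes only through the tail of its
kernel, and \eqref{cross} follows.

Summing \eqref{cross} in $j$, and using \eqref{sup} for $f$, we obtain \eqref{tame}
for $f_k$. Moreover, on the sets which define $\cE_k$ we have $\rho\le2+L_0^\ka$,
while $L_j>L_0^4$. There the second case of \eqref{cross} applies for all $j$, and so
$\cE_k(f-f_k)\lc L_0^{-1}V(\cZ_k)$. Lemma \ref{block} now gives
\begin{equation}\label{top}
\cE_k(f)\lc E_{L_k,0}(f_k,\cZ_k)+L_0^{-1/300}V(\cZ_k).
\end{equation}

Finally we apply Lemma \ref{tang} in each cube $B$ of a tiling of $\R^d$ by cubes of
side $L_k$. We let $\cY_1\subset\cZ_k$ and $\cY_0\subset\bigcup_{j>k}\cZ_j$ consist of
the $z$ for which $\cN_{L_k}(z)$ meets $B\times\Theta_{L_k}$. A sphere of radius $t$
occurs for $O((1+t/L_k)^n)$ cubes. By \eqref{count} and \eqref{incl},
\[
|P_{L_k,0}(\cZ_k)\setminus\Omega_k|\lc L_k^{C\ka-1/200}V(\cZ).
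\]
On this set $|W_{L_k,0}f_k|\lc L_k^{C\ka}$, by \eqref{tame}. Therefore
\[
E_{L_k,0}(f_k,\cZ_k)\le\int_{\Omega_k}|W_{L_k,0}f_k|^2+O(L_k^{-1/300}V(\cZ)).
\]
We insert this in \eqref{top}, sum in $k$ and use \eqref{tele}. This proves
\eqref{bessel2}, and with it Proposition \ref{light}. \qed

\appendix
\section{Proof of Lemma \ref{tang}}\label{app}

We first count tangencies between plane curves. Let
$\mathbb H_\rho=\rho\Z\times\rho^2\Z\times\rho\Z$. A function $g\in C^2(\R)$
\emph{passes through} $s=(x,y,v)\in\mathbb H_\rho$ if $|g(x)-y|\le10\rho^2$ and
$|g'(x)-v|\le10\rho$. Let $\cC_0,\cC_1$ be families of $N_0$ and $N_1$ functions, with
repetitions allowed, and let $\mu_i(s)$ be the number of members of $\cC_i$ passing
through $s$.

\begin{proposition}\label{curves}
There is an absolute constant $\eta>0$ such that, if $|g''-i|\le\eta$ for all
$g\in\cC_i$ and $i=0,1$, then for $X\ge1$
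\[
\sum_{s\in\mathbb H_1,\ 0\le x<X}(\mu_0(s)\mu_1(s))^{8/15}\lc X^{17/20}(N_0N_1)^{8/15}.
\]
\end{proposition}

If $N_0,N_1\approx X^2$, the right side is $X^{3-1/60}$. The trivial bound for the
number of points of tangency is $X^3$, and Wolff's bound for circles \cite{Wo} gives
no gain in this case. For related estimates see \cite{MO} and \cite{Ga}. Our proof
combines Christ's method of refinements \cite{Ch} with an induction on scales
modeled on Guth's \cite{Gu}.

\begin{proof}
Let $K=k^2$ with $k$ a large integer, $\eta=K^{-2}$ and $a=8/15$. Until $K$ is fixed,
implicit constants are independent of it.

Let $S\subset\mathbb H_1\cap\{0\le x<K\}$ be nonempty, with $\mu_i\ge m_i\ge1$ on $S$.
Put $\delta_i=m_i\#S/(KN_i)\lc1$ and $\delta=\min_i\delta_i\gtrsim\delta_0\delta_1$.
We claim that
\begin{equation}\label{growth}
\#S\gtrsim\delta^8K^{7/2}.
\end{equation}
Let $J$ range over $[0,K)$ and its $k$ subintervals $[lk,(l+1)k)$. Starting with all
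incidences between $S$ and the curves, apply two rules as long as possible. If a
curve has fewer than $\delta|J|/8$ remaining incidences over $J$, delete them. If a
point has no remaining incidence with one of the families, delete the point and its
incidences. The first rule deletes at most $N_iK\delta/4\le m_i\#S/4$ incidences with
$\cC_i$. Hence at most half of the points are deleted. Let $S'$ be the set of
remaining points.

Fix $s_0\in S'$ lying over $J$, and let $\ell=|J|$. Form chains $s_0,s_1,s_2,s_3$ in
$S'$ over $J$ by following remaining incidences along one curve of $\cC_0$, then one
of $\cC_1$, then one of $\cC_0$. Let $t_1,t_2,t_3$ be the increments of $x$. Each
step offers $\gtrsim\delta\ell$ different increments. So we obtain
$\gtrsim(\delta\ell)^3$ different triples with $1+|t_2|\gtrsim\delta\ell$.

We measure distances by the Heisenberg quasi-metric
\[
|x'-x|+|v'-v|+|y'-y-v(x'-x)|^{1/2}.
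\]
It is invariant under translating the curves and subtracting an affine function from
all of them, so we may assume $s_0=0$. By Taylor's formula,
\[
s_3=\big(t_1+t_2+t_3,\ \tfrac12t_2^2+t_2t_3+O(\ell),\ t_2+O(1)\big).
\]
In particular $s_3$ is within $O(\ell)$ of $s_0$. Suppose that $s_3$ lies in a given
ball of radius $O(\rho)$, where $1\le\rho\le\ell^{1/2}$. Then there are $O(\rho^2)$
choices for the pair $(t_1+t_2+t_3,t_2)$. Each determines $t_2t_3$ up to $O(\ell)$,
which leaves $O(1/\delta)$ choices for $t_3$. So among the endpoints there are
$\gtrsim\delta^4\ell^3\rho^{-2}$ which are $C\rho$-separated, for any fixed $C$.

With $(\ell,\rho)=(k,1)$ we find $\gtrsim\delta^4k^3$ points of $S'$ within $O(k)$ of
any point of $S'$. With $(\ell,\rho)=(K,k)$ we find $\gtrsim\delta^4K^2$ points of
$S'$ for which these neighborhoods are disjoint. This proves \eqref{growth}. It
follows that
\begin{equation}\label{local}
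(m_0m_1)^a\#S=(\#S)^{-1/15}K^{16/15}(\delta_0\delta_1N_0N_1)^a\lc K^{5/6}(N_0N_1)^a.
\end{equation}

For $s=(x,y,v)\in\R^3$ let $\pi_\rho s$ be the point
$(\hat x,\hat y,\hat v)\in\mathbb H_\rho$ with
\[
0\le x-\hat x<\rho,\qquad0\le v-\hat v<\rho,\qquad
0\le y-\hat y-\hat v(x-\hat x)<\rho^2.
\]
Since $|g''|\le2$, a curve through $s\in\mathbb H_1$ passes through
$\pi_Ks\in\mathbb H_K$. Fix $\hat s\in\mathbb H_K$ and consider only the curves
through it. It has $K^4$ preimages $s\in\mathbb H_1$. Those with
$\mu_i(s)\le K^{-8}\mu_i(\hat s)$ for some $i$ contribute at most
$(\mu_0(\hat s)\mu_1(\hat s))^a$ to the sum below. We sort the others by the dyadic
sizes of $\mu_0,\mu_1$ and apply \eqref{local}. This gives
\[
\sum_{\pi_Ks=\hat s}(\mu_0(s)\mu_1(s))^a\le
C(\log K)^2K^{5/6}(\mu_0(\hat s)\mu_1(\hat s))^a.
\]
Fix $K$ so that $C(\log K)^2K^{5/6}\le K^{17/20}$.

The rescaling $g\mapsto\rho^{-2}g(\rho\,\cdot)$ preserves the hypothesis, so the same
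inequality relates $\mathbb H_\rho$ to $\mathbb H_{K\rho}$. Iterate until
$\rho\ge X$. Only points with $x=0$ remain, and each curve passes through $O(1)$ of
them. Since $a\ge1/2$, the final sum is $O((N_0N_1)^a)$.
\end{proof}

\subsubsection*{Proof of Lemma \ref{tang}, conclusion}
Let $H=L^\gamma$ and $N=\#\cY_0+\#\cY_1$. The measure in question is trivially
$O(H^dL^n\#\cY_1)$. For small $\gamma$ this suffices if $L$ is bounded or
$N\ge L^{1.01}$, so we assume otherwise.

At the cost of a factor $H^C$ we restrict $x$ to a ball of radius $LH^{-10}$, which we
center at the origin, and $\om$ to a cap of radius $H^{-9}$, which we center at
$e_d$. We also restrict the curvatures $1/t$ in $\cY_i$ to an interval of length
$H^{-9}/L$ about a number $k_i$, where
$\Delta=k_1-k_0\in[(2HL)^{-1},2H/L]$. Near the ball, each sphere which contributes is
a graph $x_d=g_z(x')$ with
\[
\nabla g_z=O(H^{-9}),\qquad\partial_1^2g_z=-k_i+O(H^{-9}/L).
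\]
If $(x,\om)\in\cN_L(z)$, then $|x_d-g_z(x')|\lc H$ and
$|\partial_1g_z(x')+\om_1/\om_d|\lc HL^{-1/2}$.

Fix $x_2,\dots,x_{d-1}$. Put $\ell=H^2\Delta^{-1/2}$ and $x_1=\ell u$, and let
\[
\tilde g_z(u)=-H^{-4}\big(g_z(x')+\tfrac12k_0x_1^2\big).
\]
For $z\in\cY_i$ we have $\tilde g_z''=i+O(H^{-8})$ on the relevant $u$-interval, which
has length $O(L^{1/2})$. We extend $\tilde g_z$ to $\R$ with the same property. To
$(x,\om)$ assign the point
\[
s=\pi_1\Big(u,\ -H^{-4}\big(x_d+\tfrac12k_0x_1^2\big),\
-H^{-4}\ell\,(k_0x_1-\om_1/\om_d)\Big)\in\mathbb H_1.
\]
If $(x,\om)\in\cN_L(z)$, the last two entries of the triple differ from
$\tilde g_z(u)$ and $\tilde g_z'(u)$ by $O(H^{-1/2})$. So $\tilde g_z$ passes through
$s$.

For given $s$, the pair $(x_1,x_d)$ ranges over a set of area at most
$H^4\ell\lc H^7L^{1/2}$. For given $s$ and $x$, the number of $\om$ with
$(x,\om)\in\Gamma$ is
\[
\lc H^n\min(\mu_0(s),\mu_1(s))\le H^n(\mu_0(s)\mu_1(s))^{8/15}.
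\]
We apply Proposition \ref{curves} and integrate in $x_2,\dots,x_{d-1}$ to get
\[
|\Gamma\cap(B\times\Theta_L)|\lc H^CL^{d-2}L^{1/2}L^{17/40}N^{16/15}
\le H^CL^{n-1/140}N.
\]
The lemma follows if $\gamma$ is small enough. \qed

\end{document}
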